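# Every infinite-dimensional factor is generated by an operator without invariant projections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the invariant subspace problem relative to every factor with separable predual. Each such factor of infinite dimension is generated by a quasinilpotent operator whose only invariant projections in the factor are 0 and 1. Examples were previously known in hyperfinite factors. As a consequence, in every II₁ factor with separable predual and for every prescribed Brown measure, there is an operator whose only invariant projections are its Haagerup–Schultz projections.

## 1. Introduction

For an element $T$ of a von Neumann algebra $M$, put
$$\operatorname{Lat}_M(T)=\{p\in M:\ p=p^*=p^2,\ (1-p)Tp=0\}.$$
The invariant subspace problem relative to a factor $M$ asks whether this lattice always contains a projection other than 0 and 1; see [H, §6].

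In a II₁ factor, Haagerup and Schultz [HS] found such projections whenever the Brown measure of $T$ is not a point mass. Dykema, Sukochev and Zanin [DSZ] used them to prove an analogue of Schur's triangularization theorem. Their triangular form leaves an undivided diagonal block at each atom of the Brown measure. Whether these blocks can always be divided is exactly the relative invariant subspace problem.

The best previous negative results are all from 2026.

* OpenAI [O1] constructed a counterexample in the hyperfinite II₁ factor $R$.
* Claude [Cl] constructed one in $B(\ell^2)$, and Badea [B] gave quasinilpotent versions.
* Chan [Ch] obtained quasinilpotent generators without nontrivial invariant projections in the hyperfinite factors of types II$_\infty$ and III. That paper leaves the non-hyperfinite case open.
* For arbitrary II₁ factors with separable predual, Fang, Jiang, Ma and Shi [FJMS] proved a weaker statement: some element commutes with no nontrivial idempotent of the factor.

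I know of no previous counterexample in a non-hyperfinite factor.

**Theorem 1.** *Let $M$ be a von Neumann algebra with separable predual and no finite type I direct summand. There is a quasinilpotent $T\in M$ such that $W^*(T)=M$ and every projection in $\operatorname{Lat}_M(T)$ is central.*

*In particular, every infinite-dimensional factor with separable predual is generated by a quasinilpotent $T$ with $\operatorname{Lat}_M(T)=\{0,1\}$.*

This includes the free group factors, property (T) factors and all type III factors with separable predual. Summands of type I$_n$ with $2\le n<\infty$ must be excluded, because Schur's theorem holds in them [DP]. Separability cannot be dropped, because every element of an ultrapower of a II₁ factor has nontrivial invariant projections [FH].

The first corollary shows that the projections used in [DSZ] are, in general, all the invariant projections there are.

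**Corollary 2.** *Let $M$ be a II₁ factor with separable predual, and let $\mu$ be a compactly supported Borel probability measure on $\mathbb C$. There is $T\in M$ with Brown measure $\mu$ such that $\operatorname{Lat}_M(T)$ consists exactly of the Haagerup–Schultz projections of $T$.*

*Consequently, $\mu$ has no atoms if and only if every element of $M$ with Brown measure $\mu$ has an increasing family $(p_s)_{0\le s\le1}$ of invariant projections in $M$ with $\tau(p_s)=s$.*

**Corollary 3.** *Every infinite-dimensional factor $M$ on a separable Hilbert space is generated by an operator with no nontrivial hyperinvariant subspace. Moreover, $M'=\mathcal A\cap\mathcal A^*$ for a proper weakly closed transitive algebra $\mathcal A$.*

### Results used

Besides standard von Neumann algebra theory, the proof of Theorem 1 uses two results.

**Theorem A** [O1]. *Let $\sigma$ be an irrational rotation of the circle $\mathbb T$ with Haar measure $m$. Write $R=L^\infty(\mathbb T)\rtimes_\sigma\mathbb Z$, with implementing unitary $U$ satisfying $U^*gU=g\circ\sigma$. There is a continuous $f:\mathbb T\to[0,1]$, with exactly one zero and $\int\log f\,dm=-\infty$, such that $T_0=Uf$ is quasinilpotent and $\operatorname{Lat}_R(T_0)=\{0,1\}$.*

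**Theorem B.** *Every von Neumann algebra with separable predual is generated by two self-adjoint elements.*

Theorem B is due to Wogen [Wo] for properly infinite algebras. For type II₁ it is due to OpenAI [O2], with Willig's reduction to factors [Wi]. We use it only to obtain $W^*(T)=M$. We use Theorem A only for the type II₁ summand.

### Method

An operator may acquire invariant projections when its algebra is enlarged, so the known examples do not transfer automatically.

In §2 we show that, in any finite algebra containing $R$, the invariant projections of $T_0$ asymptotically commute with a fixed central sequence of $R$. For a generic embedding this forces them into the algebra generated by $R$ and the centre.

In §3 we use the finite-dimensional coupled-block step of [Cl], with its proof included. We replace the Hilbert space part of that argument by operator-norm averaging over a maximal abelian subalgebra. This requires no trace and no normal conditional expectation. The embeddings in §§2–3 are in the spirit of Popa's inductive constructions [P].

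In §4 a similarity turns the resulting operator into a generator. It requires the following structure.

**Definition.** A *segment* for $T\in M\subseteq B(H)$ is a triple of mutually orthogonal projections $e_0,e_1,e_2\in M$ such that $e_0$ has central support 1 and, for $j=0,1$, we have $Te_j=e_{j+1}T$ and $T$ maps $e_jH$ bijectively onto $e_{j+1}H$.

We will also use the following observation. If $\operatorname{Lat}_M(T)$ is central and $g\in M$ is invertible, then $\operatorname{Lat}_M(gTg^{-1})$ is central. Indeed, for $p$ in the latter lattice, the range projection of $g^{-1}p$ is $T$-invariant. It is therefore a central projection $z$, and $pH=gzH=zH$.

## 2. Algebras of type II₁

Take $T_0=Uf$ from Theorem A. Then
$$T_0^n=U^ne^{S_n},\qquad S_n=\sum_{j=0}^{n-1}\log f\circ\sigma^j .$$
A bounded sequence $(x_k)$ in $R$ is *central* if $\|[x_k,y]\|_2\to0$ for all $y\in R$.

**Lemma 2.1.** *There are integers $n_k\ge1$ and reals $r_k$ such that $m(|S_{n_k}-r_k|<k)\le1/k$, and the projections*
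$$F_k=1_{\{S_{n_k}>r_k\}},\qquad \widetilde F_k=U^{n_k}F_kU^{-n_k}$$
*form central sequences with traces in $[1/6,5/6]$.*

*Proof.* Let $c_n$ be a median of $S_n$. Suppose that some $C$ satisfies $m(|S_n-c_n|>C)<1/3$ for all $n$. In the identity $S_{n+1}=S_n+S_1\circ\sigma^n$, all three functions are then within $C$ of their medians on a set of positive measure. Hence $|c_{n+1}-c_n-c_1|\le3C$, and $c_n/n$ is bounded. This is impossible, since $S_n/n\to-\infty$ almost everywhere by the ergodic theorem.

So there is $n_k$ with $m(|S_{n_k}-c_{n_k}|>2k^2)\ge1/3$. One of the two tails has measure at least $1/6$. Divide the interval of length $2k^2$ between $c_{n_k}$ and that tail into $k$ equal intervals. The interior of one of them has mass at most $1/k$ for the law of $S_{n_k}$. Let $r_k$ be its midpoint. This gives the measure estimate and the trace bounds.

Since $S_n\circ\sigma-S_n=\log f\circ\sigma^n-\log f$, we have
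$$\|F_k\circ\sigma-F_k\|_2^2\le 1/k+2m(|\log f|\ge k/2)\longrightarrow0.$$
Thus $F_k$ and $\widetilde F_k$ asymptotically commute with $U$. They also commute with $L^\infty(\mathbb T)$, so both sequences are central. ∎

**Lemma 2.2.** *Let $R\subseteq M$ be a unital inclusion, where $M$ has a faithful normal tracial state $\tau$. If $p\in\operatorname{Lat}_M(T_0)$, then $\|[p,F_k]\|_2\to0$.*

*Proof.* Put $X_k=e^{-r_k}T_0^{n_k}=U^{n_k}w_k$, where $w_k=e^{S_{n_k}-r_k}$. The projection onto the graph of $X_k$ is
$$\Gamma_k=\begin{pmatrix}1&0\\0&U^{n_k}\end{pmatrix}\frac1{1+w_k^2}\begin{pmatrix}1&w_k\\w_k&w_k^2\end{pmatrix}\begin{pmatrix}1&0\\0&U^{-n_k}\end{pmatrix}.$$
Give $M_2(M)$ the trace $\operatorname{Tr}(x)=\tau(x_{11})+\tau(x_{22})$. By Lemma 2.1,
$$\|\Gamma_k-\operatorname{diag}(1-F_k,\widetilde F_k)\|_2\to0.\tag{1}$$

Let $P=\operatorname{diag}(p,p)$. The range projection of $\left(\begin{smallmatrix}p&0\\X_kp&0\end{smallmatrix}\right)$ has trace $\tau(p)$. It lies under $\Gamma_k$, and it lies under $P$ because $p$ is invariant. Therefore $\operatorname{Tr}(\Gamma_kP\Gamma_kP)\ge\tau(p)$, and
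$$\|[\Gamma_k,P]\|_2^2=2\operatorname{Tr}(\Gamma_kP)-2\operatorname{Tr}(\Gamma_kP\Gamma_kP)\le2\tau\big(p(\widetilde F_k-F_k)\big)+o(1).$$
The sequence $\widetilde F_k-F_k$ is central in the factor $R$ and has trace zero, so it tends to zero ultraweakly. Hence $\|[\Gamma_k,P]\|_2\to0$, and (1) gives the claim. ∎

**Lemma 2.3.** *Let $P$ be a unital type II₁ subalgebra of a tracial von Neumann algebra $M$. Let $F\in P$ be a projection whose centre-valued trace in $P$ is a scalar $\lambda\in[1/6,5/6]$. Then for $x\in M$,*
$$\operatorname{dist}_2(x,P'\cap M)\le24\sup_{u\in\mathcal U(P)}\|[x,uFu^*]\|_2 .$$

*Proof.* Call the supremum $\kappa$. In this proof "trace" means the centre-valued trace of $P$.

Let $e,e'\in P$ be orthogonal projections of trace $1/6$. Choose a projection $h\perp e+e'$ of trace $\lambda-1/6$. Both $e+h$ and $e'+h$ are unitarily conjugate to $F$, so $\|[x,e-e']\|_2\le2\kappa$. A symmetry of trace zero is a sum of three such differences, so its commutator with $x$ has 2-norm at most $6\kappa$.

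Any symmetry can be written $e_1+e_2-e_3-e_4$, with orthogonal projections $e_1\sim e_2$ and $e_3\sim e_4$. It is the product of the trace-zero symmetries $e_1-e_2+e_3-e_4$ and $e_1-e_2-e_3+e_4$. This gives the bound $12\kappa$ for all symmetries, and by convexity for all self-adjoint contractions.

Hence $\|x-uxu^*\|_2\le24\kappa$ for all $u\in\mathcal U(P)$. Finally, $E_{P'\cap M}(x)$ lies in the 2-norm closed convex hull of the elements $uxu^*$. ∎

**Proposition 2.4.** *Let $M$ be of type II₁ with separable predual. There is a unital embedding $\pi:R\to M$ such that $\operatorname{Lat}_M(\pi(T_0))$ is central. The operator $\pi(T_0)$ is quasinilpotent and has a segment.*

*Proof.* Fix a faithful normal tracial state $\tau$, and let $Z$ be the centre of $M$. The unital embeddings $R\to M$ preserve the trace. With the topology of pointwise 2-norm convergence, they form a nonempty completely metrizable space. Put
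$$d(x,\pi)=\operatorname{dist}_2(x,\pi(R)\vee Z).$$
This is the infimum of the continuous functions $\pi\mapsto\|x-\sum_i\pi(a_i)z_i\|_2$, over finite families $a_i\in R$, $z_i\in Z$. So it is upper semicontinuous in $\pi$, and the sets
$$O(x,l)=\{\pi:\ 24\|[x,\pi(F_k)]\|_2>d(x,\pi)-1/l\ \text{ for some }k\ge l\}$$
are open.

We show that $O(x,l)$ is dense. Write $R=(\bigcup_nR_n)''$ with increasing unital matrix algebras $R_n$. Given $\pi$ and $n$, it suffices to find an element of $O(x,l)$ that agrees with $\pi$ on $R_n$.

By centrality there are projections $F_k'\in R_n'\cap R$ with $\tau(F_k')=\tau(F_k)$ and $\|F_k-F_k'\|_2\to0$. Fix $k\ge l$ with $48\|x\|\,\|F_k-F_k'\|_2<1/(2l)$. The algebra $P=\pi(R_n)'\cap M$ is of type II₁, and $P'\cap M=\pi(R_n)\vee Z$. The projection $\pi(F_k')$ lies in a unital II₁ subfactor of $P$, so its centre-valued trace is the scalar $\tau(F_k)$. Lemma 2.3 gives $u\in\mathcal U(P)$ with
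$$24\|[x,u\pi(F_k')u^*]\|_2>\operatorname{dist}_2(x,\pi(R_n)\vee Z)-1/(2l).$$
The embedding $\pi'=u\pi(\cdot)u^*$ agrees with $\pi$ on $R_n$. The distance on the right is therefore at least $d(x,\pi')$, and $\pi'\in O(x,l)$.

By Baire's theorem, some $\pi$ lies in $O(x,l)$ for all $l$ and all $x$ in a countable 2-norm dense set. For these $x$, and by continuity for all $x\in M$,
$$d(x,\pi)\le24\limsup_k\|[x,\pi(F_k)]\|_2 .$$
By Lemma 2.2, every $p\in\operatorname{Lat}_M(\pi(T_0))$ belongs to $\pi(R)\vee Z\cong R\,\overline\otimes\,Z$. Thus $p$ is a measurable field of projections in $\operatorname{Lat}_R(T_0)=\{0,1\}$, and $p\in Z$.

For the segment, take a small closed arc $I$ such that $I,\sigma I,\sigma^2I$ are disjoint and avoid the zero of $f$. Put $e_j=\pi(1_{\sigma^jI})$. The projection $e_0$ has nonzero scalar centre-valued trace, so it has central support 1. ∎

## 3. Properly infinite algebras

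Throughout this section, $N$ is properly infinite with separable predual and centre $Z$.

### 3.1. A binary tower

Consider a sequence of mutually commuting unital copies of $M_2(\mathbb C)$ in $N$. Let $e_n^-,e_n^+$ be the diagonal matrix units of the $n$th copy. Let $P_n$ be the relative commutant in $N$ of the first $n$ copies, and put
$$A_n=W^*(e_j^\pm:j>n)\subseteq P_n .$$

**Proposition 3.1.** *The copies can be chosen so that:*

*(a) $A_n$ is maximal abelian in $P_n$ for every $n\ge0$;*

*(b) $\bigcap_nP_n=Z$;*

*(c) for every normal state $\varphi$ and every sequence of projections $f_n\in P_n$,*
$$\limsup_n\varphi\big(e_n^+f_n+e_n^-(1-f_n)\big)\ge1/2 .$$

*Proof.* For an abelian von Neumann subalgebra $C\subseteq N$ and $\psi\in N_*$, put
$$\Delta(C,\psi)=\|\psi|_{C'\cap N}\|-\|\psi|_C\|.$$
This quantity is nonnegative, is 2-Lipschitz in $\psi$, and decreases as $C$ grows. By Hahn–Banach, $C$ is maximal abelian exactly when $\Delta(C,\cdot)=0$. If $C_j$ increases to $C$, then $\Delta(C_j,\psi)\to\Delta(C,\psi)$: use ultraweak compactness for the first term and Kaplansky density for the second. If $C$ is spanned by a finite partition of unity $(c_i)$, then
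$$\Delta(C,\psi)=\sum_i\big(\|\psi|_{c_iNc_i}\|-|\psi(c_i)|\big).\tag{2}$$

Suppose the first $n$ copies have been chosen, and let $C_n$ be their diagonal algebra. Then $N=M_{2^n}(\mathbb C)\otimes P$, where $P=P_n$ is properly infinite with centre $Z$. Any unital system of $2^k\times2^k$ matrix units in $P$ supplies $k$ further copies.

Fix $\psi\in N_*$ and $\varepsilon>0$. Choose a projection $q\in P$ with $q\sim1-q\sim1$ in $P$ and
$$\|\psi-\psi_q\|<\varepsilon,\qquad\text{where }\psi_q=\psi(q\,\cdot\,q).$$
A long partial sum of a countably infinite partition of unity into projections equivalent to 1 will do. We describe three ways to extend the tower.

*Extension A.* Take a maximal abelian $B\subseteq P$ containing $q$. Then $C_n\otimes B$ is maximal abelian in $N$. So some finite-dimensional $B_0\subseteq B$ containing $q$ satisfies $\Delta(C_n\otimes B_0,\psi_q)<\varepsilon$.

List the minimal projections of $B_0$ under $q$ as $g_1,\dots,g_{2^k}$, padding with zeros so that $k\ge1$. Write $1-q=\sum_{i=1}^{2^k}r_i$ with $r_i\sim1$. The projections $g_i+r_i$ are all equivalent to 1, so they form the diagonal of $k$ further copies. Formula (2) gives $\Delta(C_{n+k},\psi_q)=\Delta(C_n\otimes B_0,\psi_q)$. Hence
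$$\Delta(C_{n+k},\psi)<3\varepsilon .$$

For the other two extensions, note the following. For any $k\ge1$ we can write $P=M_{2^k}(\mathbb C)\otimes Q$ with $q=\omega\otimes1$, where $\omega$ projects onto $\mathbb C(1,\dots,1)$. The map $y\mapsto q(1\otimes y)$ identifies $Q$ with $qPq$, and
$$q\Big(\sum_ie_{ii}\otimes y_i\Big)q=q\Big(1\otimes2^{-k}\sum_iy_i\Big).\tag{3}$$

*Extension B, when $\psi|_Z=0$.* The functional $\chi=\psi|_{qPq}$ has norm at most $\varepsilon$ on the centre $qZ$. Therefore the convex hull of its unitary orbit has distance at most $\varepsilon$ from 0. Otherwise Hahn–Banach would give a contraction $x\in qPq$ with $\inf_u\operatorname{Re}\chi(uxu^*)>\varepsilon$, and Dixmier's approximation theorem would give a central contraction $z$ with $\operatorname{Re}\chi(z)>\varepsilon$.

So there are $k\ge1$ and unitaries $u_1,\dots,u_{2^k}\in qPq$ with
$$\Big\|2^{-k}\sum_i\chi(u_i\,\cdot\,u_i^*)\Big\|<2\varepsilon.$$
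Decompose $P$ as above for this $k$. As new matrix units take the conjugates of $e_{ij}\otimes1$ by $\sum_ie_{ii}\otimes u_i$. Then $P_{n+k}$ consists of the elements $\sum_ie_{ii}\otimes u_iyu_i^*$ with $y\in Q$. By (3),
$$\|\psi|_{P_{n+k}}\|<3\varepsilon .$$

*Extension C, when $\psi$ is a state.* Use the decomposition above with $k=1$. For a projection $f\in P_{n+1}$, put $x=e_{n+1}^+f+e_{n+1}^-(1-f)$. By (3), $qxq=q/2$. Hence $\psi(x)>1/2-2\varepsilon$ for every such $f$.

Now take countable norm-dense subsets of $N_*$, of the functionals in $N_*$ vanishing on $Z$, and of the normal states. Interleave the three extensions so that each member of these sets is treated infinitely often, with $\varepsilon\to0$.

Extension A makes $A_0$ maximal abelian in $N$. Since $A_0=C_n\otimes A_n$, this gives (a). By Extension B, every normal functional that vanishes on $Z$ vanishes on $\bigcap_nP_n$, which gives (b). Extension C gives (c). ∎

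### 3.2. Coupled blocks

A *block* is a nilpotent operator $t$ with a cyclic vector on a finite-dimensional Hilbert space $K$. Its invariant subspaces are the ranges of its powers. Put $\mathcal I(t)=t^2\mathbb C[t]$. On $K\otimes\mathbb C^D$, let $E^-$ and $E^+$ be the projections onto the first *slot* $K\otimes\delta_0$ and the last slot $K\otimes\delta_{D-1}$.

The next construction is from [Cl]; see also [B, §§2–3] and [Ch, §2]. We need its third property in a different form from the one stated there.

**Lemma 3.2.** *Given a block $t$ on $K$ and $\varepsilon>0$, there are an even $D\ge6$, a block $t'$ on $K'=K\otimes\mathbb C^D$, and a unit vector $\xi\in K'$ such that:*

*(i) $\|t'-t\otimes1\|<\varepsilon$;*

*(ii) for contractions $b^\pm\in\mathcal I(t)$, some contraction in $\mathcal I(t')$ is within $\varepsilon$ of $(b^-\otimes1)E^-+(b^+\otimes1)E^+$;*

*(iii) if $\langle v,\xi\rangle\ne0$, then $\mathcal I(t')v\supseteq E^+K'$ and $\mathcal I(t')^*v\supseteq E^-K'$.*

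*Proof.* Let $d=\dim K$, and let $\eta>0$ be small. Let $Q_r$ be the Taylor polynomial of $(1-z^2)^{-1/r}$ modulo $z^d$. As $r\to\infty$, $Q_r\to1$ coefficientwise. So for a large integer $r$, it has no zeros in $|z|\le1/\eta$. Factoring $(1-z^2)Q_r^r$ gives numbers $\lambda_0=-1$, $\lambda_{D-1}=1$, and $|\lambda_i|\le\eta$ for $0<i<D-1$, with
$$\prod_{i=0}^{D-1}(1-\lambda_iz)\equiv1\pmod{z^d}.$$
By inserting zeros in this list, we may assume that $D$ is even and $D\ge2d+4$.

Let $s$ be the nilpotent shift $\delta_i\mapsto\delta_{i+1}$ on $\mathbb C^D$, and put
$$X=t\otimes1,\qquad Y=t\otimes\operatorname{diag}(\lambda_i)+\eta\,(1\otimes s).$$
These operators commute. As a matrix over the commutative ring $\mathbb C[t]$, $Y$ has characteristic polynomial $\prod_i(x-\lambda_it)=x^D$. Thus $Y^D=0$.

Let $\zeta$ be cyclic for $t$. The vectors
$$g_{i+dj}=X^iY^j(\zeta\otimes\delta_0)\qquad(0\le i<d,\ 0\le j<D)$$
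form a basis, because $g_{i+dj}$ equals $\eta^jt^i\zeta\otimes\delta_j$ plus terms in earlier slots. Put $g_{dD}=0$. For $c>0$, define $t'g_l=cg_{l+1}$ when $d$ divides $l+1$, and $t'g_l=g_{l+1}$ otherwise. Then $t'$ is a block, $(t')^d=cY$, and $t'\to X$ as $c\to0$. This gives (i).

For (ii), write $b^\pm=t^2\beta^\pm(t)$, where the degrees and coefficients of the polynomials $\beta^\pm$ are bounded in terms of $t$ alone. We have $\|Y-X(E^+-E^-)\|\le\eta(1+\|t\|)$. Therefore
$$b=\sum_\pm\tfrac12(Y^2\pm t'Y)\,\beta^\pm(t')\in\mathcal I(t')$$
differs from the required operator by $O(\eta+\|t'-X\|)$, with a constant depending only on $t$. Dividing $b$ by $\max(1,\|b\|)$ at most doubles the error. Choose first $\eta$ and then $c$ small enough.

For (iii), put $V_l=\operatorname{ran}(t')^l$. Since $E^-Y=-XE^-$ and $YE^+=XE^+$, we have $E^-Y^d=0=Y^dE^+$. Hence
$$E^-K'\subseteq V_{d^2}^\perp,\qquad E^+K'\subseteq\ker(t')^{d^2}=V_{dD-d^2}\subseteq V_{d^2+3}.$$
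Take a unit vector $\xi\in V_{d^2+1}\ominus V_{d^2+2}$, and suppose $\langle v,\xi\rangle\neq0$. Then $v\notin V_{d^2+2}$, so $\mathbb C[t']v\supseteq V_{d^2+1}$ and $\mathcal I(t')v\supseteq V_{d^2+3}$. Also $v\notin V_{d^2+1}^\perp$, so $\mathbb C[t'^*]v\supseteq V_{d^2+2}^\perp$ and $\mathcal I(t')^*v\supseteq V_{d^2}^\perp$. ∎

**Lemma 3.3.** *Let $t'$ be as in Lemma 3.2, and let $\alpha>0$. There is $L\ge1$ with the following property. For every abelian von Neumann algebra $A$ with separable predual and every $h\in B(K')\otimes A$ with $0\le h\le1$, there are a projection $f\in A$, finitely many contractions $x_i,y_i\in B(K')$, and elements $B_i,C_i\in\mathcal I(t')\otimes A$ such that $\sum\|B_i\|\le L$, $\sum\|C_i\|\le L$, and*
$$\Big\|E^+\otimes f-\sum_iB_ihx_i\Big\|\le\alpha,\qquad\Big\|E^-\otimes(1-f)-\sum_iy_i(1-h)C_i\Big\|\le\alpha .$$

*Proof.* Let $(\zeta_i)$ be an orthonormal basis of $E^+K'$. For each $v$ in the compact set
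$$\Omega=\{v:\|v\|\le1,\ |\langle v,\xi\rangle|\ge1/2\},$$
property (iii) gives $b_i\in\mathcal I(t')$ with $b_iv=\zeta_i$. The same $b_i$ satisfy $\sum_i\|b_iv'-\zeta_i\|<\alpha$ for all $v'$ near $v$. A finite subcover yields finitely-valued Borel maps $b_i:\Omega\to\mathcal I(t')$ with $\sum_i\|b_i(v)v-\zeta_i\|<\alpha$ on $\Omega$. These maps do not depend on $A$ or $h$.

Write $A=L^\infty(\Sigma)$, and let $f$ be the indicator of $\{s:\langle h(s)\xi,\xi\rangle\ge1/2\}$. Put $B_i(s)=b_i(h(s)\xi)$ on this set and $B_i(s)=0$ elsewhere. With $x_i=\langle\cdot,\zeta_i\rangle\xi$, the first estimate follows.

Off this set, $(1-h(s))\xi\in\Omega$. Repeat the argument with $1-h$, $\mathcal I(t')^*$ and $E^-$, and take adjoints. ∎

### 3.3. The operator

**Proposition 3.4.** *The algebra $N$ contains a quasinilpotent operator that has a segment and only central invariant projections.*

*Proof.* **Step 1: construction.** Start with $K_0=\mathbb C$ and $t_0=0$. Apply Lemma 3.2 to $t_{n-1}$ with a tolerance $\varepsilon_n$, obtaining a block $t_n$ on $K_n=K_{n-1}\otimes\mathbb C^{D_n}$. Let $d_n=\dim K_n$, and let $L_n$ be the constant of Lemma 3.3 for $t_n$ and $\alpha=2^{-n}$.

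These data are fixed before $\varepsilon_{n+1}$ is chosen. We can therefore make the tails $\rho_n=\sum_{j>n}\varepsilon_j$ so small that $L_n\rho_n\le2^{-n}$, and that every operator $S$ with $\|S-t_n\otimes1\|\le\rho_n$ has the following two properties:
$$\|S^{d_n}\|\le2^{-nd_n};\tag{4}$$
$$\text{for each contraction }b\in\mathcal I(t_n),\ b\otimes1\text{ is within }2^{-n}\text{ of a polynomial in }S.\tag{5}$$
Step 5 imposes one more smallness condition on $\rho_1$, depending only on $t_1$.

As in [Ch, §4], we split off a two-dimensional tensor factor. Write $\mathbb C^{D_n}=\mathbb C^2\otimes\mathbb C^{D_n/2}$, so that the first and last basis vectors become $\delta^-\otimes w_n$ and $\delta^+\otimes w_n$ for a unit vector $w_n$. Form the infinite tensor product $G=\bigotimes_n(\mathbb C^{D_n/2},w_n)$, and put
$$M=N\,\overline\otimes\,B(G).$$
Since $N$ is properly infinite, $M\cong N$. We identify $N$ with $N\otimes1$.

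Represent $B(\mathbb C^{D_n})$ in $M$ using the $n$th copy of $M_2(\mathbb C)$ from Proposition 3.1 and the $n$th factor of $G$. This gives increasing unital subalgebras $B(K_n)\subseteq M$. Let $T$ be the norm limit of the $t_n$. Then $\|T-t_n\|\le\rho_n$, so $T$ is quasinilpotent by (4).

Let $W_n\in1\otimes B(G)$ be the projection onto $w_n$ in the $n$th factor. The end-slot projections of stage $n$ are $E_n^\pm=e_n^\pm W_n$. The projections $q_n=\prod_{j>n}W_j$ increase strongly to 1. Each $q_n$ commutes with $N$ and with $B(K_n)$, and multiplication by $q_n$ identifies $B(K_n)\otimes P_n$ with $q_nMq_n$.

Fix $p\in\operatorname{Lat}_M(T)$.

**Step 2: approximate invariance.** We claim that
$$\|(1-p)Bq_np\|\le\rho_n\|B\|\qquad(B\in\mathcal I(t_n)\otimes A_n).\tag{6}$$
Let $A_{n,m}$ be generated by the $e_j^\pm$ with $n<j\le m$. For each contraction $B\in\mathcal I(t_n)\otimes A_{n,m}$, there is a contraction $b\in\mathcal I(t_m)$ with
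$$\|b-BW_{n+1}\cdots W_m\|\le\varepsilon_{n+1}+\dots+\varepsilon_m .$$
This is trivial for $m=n$. For the induction step, write $B=B^-e_m^-+B^+e_m^+$ and approximate each $B^\pm W_{n+1}\cdots W_{m-1}$ by a contraction in $\mathcal I(t_{m-1})$. The two errors occupy the orthogonal slots $E_m^\pm$, so together they have norm equal to their maximum. Lemma 3.2(ii) adds at most $\varepsilon_m$.

By (5) and the invariance of $p$,
$$\|(1-p)BW_{n+1}\cdots W_m\,p\|\le\rho_n+2^{-m}.$$
For a general contraction $B\in\mathcal I(t_n)\otimes A_n$, take conditional expectations onto $A_{n,m}$ with respect to a faithful normal state on the abelian algebra $A_n$. They give contractions $B_m\in\mathcal I(t_n)\otimes A_{n,m}$ converging strongly to $B$. Then $B_mW_{n+1}\cdots W_m\to Bq_n$ strongly, and (6) follows.

**Step 3: averaging.** By the Markov–Kakutani theorem, the ultraweakly closed convex hull of $\{upu^*:u\in\mathcal U(A_n)\}$ contains an element $\tilde h$ that commutes with $A_n$. By Proposition 3.1(a),
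$$q_n\tilde hq_n=hq_n\quad\text{for some }h\in B(K_n)\otimes A_n,\ 0\le h\le1 .$$
Apply (6) to $Bu$ and to $u^*B$, for $u\in\mathcal U(A_n)$. It shows that both $(1-p)Bq_n\,upu^*$ and $u(1-p)u^*\,Bq_np$ have norm at most $\rho_n\|B\|$. These bounds pass to convex combinations and ultraweak limits. Multiplying by $q_n$ on the right and on the left respectively, we get
$$\|(1-p)Bhq_n\|\le\rho_n\|B\|,\qquad\|(1-h)Bq_np\|\le\rho_n\|B\|.$$

Lemma 3.3, applied to $h$, supplies a projection $f_n\in A_n$. Put
$$z_n^+=e_n^+f_n,\qquad z_n^-=e_n^-(1-f_n).$$
Since $W_nq_n=q_{n-1}$ and $2^{-n}+L_n\rho_n\le2^{1-n}$, the two estimates of that lemma give
$$\|(1-p)z_n^+q_{n-1}\|\le2^{1-n},\qquad\|p\,z_n^-q_{n-1}\|\le2^{1-n}.\tag{7}$$

**Step 4: $p$ is central.** The projections $z_n^\pm\in A_{n-1}$ all commute. Put
$$z^\pm=\bigwedge_m\bigvee_{n>m}z_n^\pm .$$
These lie in $\bigcap_nA_n$, so they are central by Proposition 3.1(b).

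Write $\bigvee_{n>m}z_n^+$ as an orthogonal sum of projections in $A_0$, one under each $z_n^+$. Since $q_m\le q_{n-1}$ for $n>m$, (7) gives
$$\|(1-p)z^+q_m\|\le\sum_{n>m}2^{1-n}.$$
Letting $m\to\infty$ yields $z^+\le p$. In the same way, $z^-\le1-p$.

For every normal state $\varphi$ of $N$, Proposition 3.1(c) gives
$$\varphi(z^+\vee z^-)\ge\limsup_n\varphi(z_n^++z_n^-)\ge1/2 .$$
So no normal state is supported on the complement of $z^+\vee z^-$. Hence $z^+\vee z^-=1$, and $p=z^+$ is central.

**Step 5: a segment.** Write $M=B(K_1)\otimes Q$, acting on $K_1\otimes H_0$. Let $\zeta$ be cyclic for $t_1$, and define $x:H_0\to K_1\otimes H_0$ by $x\eta=\zeta\otimes\eta$. The row
$$(x,Tx,\dots,T^{d_1-1}x):H_0^{d_1}\to K_1\otimes H_0$$
is a square matrix over $Q$. It is invertible when $T$ is replaced by $t_1$, so it is invertible if $\rho_1$ is small enough. As $d_1\ge6$, one row $y$ of its inverse satisfies $yT^jx=\delta_{j,2}$ for $0\le j\le4$.

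Put $\Pi_j=T^jxyT^{2-j}\in M$ for $j=0,1,2$. Then $\Pi_i\Pi_j=\delta_{ij}\Pi_j$ and $\operatorname{ran}\Pi_j=\operatorname{ran}T^jx$. For $j=0,1$, we have $T\Pi_j=\Pi_{j+1}T$, and $T$ maps $\operatorname{ran}\Pi_j$ bijectively onto $\operatorname{ran}\Pi_{j+1}$. No nonzero central projection annihilates $\Pi_0$.

Let $\Pi_3=1-\Pi_0-\Pi_1-\Pi_2$ and $g=(\sum_{j=0}^3\Pi_j^*\Pi_j)^{1/2}$. Then $g$ is invertible and $g^2\Pi_j=\Pi_j^*g^2$. So the elements $g\Pi_jg^{-1}$, $j=0,1,2$, are mutually orthogonal projections, and they form a segment for $gTg^{-1}$. This operator is still quasinilpotent and has only central invariant projections. ∎

## 4. Generators

The next lemma uses the classical device of storing generators in disjoint parts of the spectrum of a positive operator.

**Lemma 4.1.** *Let $M$ have separable predual. Suppose that $T\in M$ has a segment and that $\operatorname{Lat}_M(T)$ is central. Then $W^*(gTg^{-1})=M$ for some invertible $g\in M$.*

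*Proof.* By Theorem B, $e_0Me_0$ is generated by two positive elements $a,b$ whose spectra in this corner lie in $[1,2]$. For $j=1,2$, let $v_j$ be the polar part of $T^je_0$; it is a partial isometry from $e_0$ onto $e_j$. Fix $\Lambda>\|T\|$. Define invertible elements $g_j\in e_jMe_j$ by
$$g_1Te_0=\Lambda v_1a,\qquad g_2T^2e_0=3\Lambda^2v_2ba .$$
Put $g=g_1+g_2+1-e_1-e_2$ and $S=gTg^{-1}$.

For $j=0,1$ we have $Se_j=e_{j+1}S$, so $S^*S$ commutes with $e_0$ and $e_1$. The defining equations give
$$Se_0=\Lambda v_1a,\qquad Se_1=3\Lambda v_2bv_1^* .$$
Let $r=1-e_0-e_1$. Since $Tr=(1-e_1-e_2)T$, we have $Sr=Tg^{-1}r$. Also $\|g_2^{-1}\|\le\|T\|^2/(3\Lambda^2)\le1$, so $\|Sr\|\le\|T\|$. Consequently
$$|S|=\Lambda a\ \oplus\ 3\Lambda v_1bv_1^*\ \oplus\ |Sr| .$$
The three summands have spectra in the disjoint intervals $[\Lambda,2\Lambda]$, $[3\Lambda,6\Lambda]$ and $[0,\|T\|]$.

Hence $Q=W^*(S)$ contains $e_0$, $a$ and $v_1bv_1^*$. It contains $v_1=Se_0(\Lambda a)^{-1}$, and so also $b$. Thus $e_0Me_0\subseteq Q$.

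The central support of $e_0$ in $Q$ belongs to $\operatorname{Lat}_M(S)$, so it is central in $M$. It therefore equals 1. Choose partial isometries $u_i\in Q$ with $u_i^*u_i\le e_0$ and $\sum_iu_iu_i^*=1$. Every $x\in M$ then satisfies
$$x=\sum_{i,j}u_i(u_i^*xu_j)u_j^*\in Q.\qquad∎$$

**Proof of Theorem 1.** Write $M$ as the direct sum of a type II₁ algebra and a properly infinite algebra, omitting a zero summand. Take the direct sum of the operators given by Propositions 2.4 and 3.4. It is quasinilpotent, has a segment, and has only central invariant projections. Apply Lemma 4.1. Similarity preserves quasinilpotence and centrality of the lattice. ∎

## 5. Proofs of the corollaries

We use the main theorem of [HS] in the following form. Let $T$ belong to a II₁ factor and have Brown measure $\nu_T$. For each Borel set $B\subseteq\mathbb C$, there is a largest invariant projection $P(T,B)$ such that the Brown measure of the restriction of $T$ to it is concentrated on $B$. Its trace is $\nu_T(B)$.

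**Proof of Corollary 2.** Write $\mu=\mu_c+\sum_im_i\delta_{\lambda_i}$, with $\mu_c$ atomless, the $\lambda_i$ distinct and $m_i>0$. Choose a partition of unity $1=e_c+\sum_ie_i$ in $M$ with $\tau(e_i)=m_i$. By Theorem 1, each $e_iMe_i$ contains a quasinilpotent contraction $Q_i$ with no nontrivial invariant projection.

If $e_c\ne0$, choose a maximal abelian subalgebra of $e_cMe_c$. It is diffuse with separable predual, so it is generated by a normal element $V$ whose distribution with respect to $\tau$ is $\mu_c$. Put
$$T=V\oplus\bigoplus_i(\lambda_ie_i+Q_i).$$
Its Brown measure is $\mu$. Maximality and equality of traces give
$$P(T,B)=1_B(V)+\sum_{\lambda_i\in B}e_i .$$

Let $0\ne p\in\operatorname{Lat}_M(T)$. In $pMp$, take the Haagerup–Schultz projections $p_i$ of $Tp$ for the sets $\{\lambda_i\}$, and $p_c$ for the complement of their union. These projections are $T$-invariant, so maximality gives $p_i\le e_i$ and $p_c\le e_c$. Their traces sum to $\tau(p)$, whence $p=p_c+\sum_ip_i$.

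Each $p_i$ is 0 or $e_i$. Since $V$ is normal, $\|p_cV(1-p_c)\|_2=\|(1-p_c)Vp_c\|_2=0$. So $p_c$ commutes with $V$ and is a spectral projection of $V$. Thus $p=P(T,B)$ for some Borel set $B$.

If $\mu$ has an atom $\lambda_1$, every invariant projection of this $T$ either dominates $e_1$ or is orthogonal to it. An increasing family $(p_s)$ of invariant projections with $\tau(p_s)=s$ is then impossible. If $\mu$ has no atoms, choose increasing Borel sets $B_s$ with $\mu(B_s)=s$. For any $S$ with Brown measure $\mu$, the projections $P(S,B_s)$ form such a family. ∎

**Proof of Corollary 3.** Take $T$ from Theorem 1 and put $\mathcal A=\{T\}'$. This algebra is weakly closed, and it is proper because $T$ is not scalar. We have $\mathcal A\cap\mathcal A^*=W^*(T)'=M'$. The projection onto an $\mathcal A$-invariant subspace commutes with $M'$ and is $T$-invariant. So it belongs to $\operatorname{Lat}_M(T)=\{0,1\}$. ∎
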